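\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Inn}{\operatorname{Inn}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Iso}{\operatorname{Iso}}
\newcommand{\Lin}{\operatorname{Lin}}
\newcommand{\Con}{\operatorname{Con}}
\newcommand{\inn}{\operatorname{inn}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\F}{\mathbb F}
\newcommand{\D}{\mathcal D}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Quasiprimitive groups and isomorphism problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

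\begin{abstract}
Embeddings into wreath products reduce many questions about a quasiprimitive
group to questions about its components. We use canonical embeddings of this
kind to prove that normalisers of finite quasiprimitive groups in the symmetric
group can be computed, and their permutational isomorphism decided, in
polynomial time. From this we obtain a polynomial-time isomorphism test for all
groups with trivial Frattini subgroup, given by their multiplication tables,
and a test running in time $n^{\log\log n+O(1)}$ for all groups of order $n$
with abelian Fitting subgroup.
\end{abstract}
\maketitle

\section{Introduction}

A permutation group is often best understood through the groups that contain
it. Kov\'acs~\cite{kov} introduced blow-ups in order to describe the inclusions
of primitive groups into wreath products in product action. Baddeley, Praeger
and Schneider~\cite{bps} carried this notion over to {\em quasiprimitive}
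groups, that is, to groups in which every non-trivial normal subgroup is
transitive. They examined how far such a group is determined by its components.
Behind this lies the basic recognition problem: given two quasiprimitive groups,
decide whether they are the same up to a relabelling of the points, and find all
such relabellings. For two equal groups this asks for the normaliser in the
symmetric group.

The normaliser problem is one of the standard hard problems on permutation
groups~\cite{luks}. For arbitrary groups of degree $n$, Wiebking~\cite{wie}
solved it in time $2^{O(n)}$. Polynomial-time algorithms were found for simple
groups by Luks and Miyazaki~\cite{lm}, and for primitive groups of product
action type by Siccha~\cite{sic}. For primitive groups in general, the best
published bound known to us is $2^{O(\log^3n)}$, due to Roney-Dougal and
Siccha~\cite{rds}; see also~\cite{crd}.

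The corresponding problem for abstract groups is to decide whether two
multiplication tables of size $n$ define isomorphic groups. The general bound
is $n^{O(\log n)}$. Babai, Codenotti and Qiao~\cite{bcq}, building
on~\cite{bcgq}, obtained polynomial time for groups with no non-trivial abelian
normal subgroup. Once such subgroups are allowed, one must decide whether two
linear groups are conjugate. The efficient algorithms that we know of avoid the
general case of this question by restricting the groups. They cover, for
instance, groups with abelian Sylow towers~\cite{bq} and groups of cube-free
order~\cite{dw}. Grochow and Qiao~\cite{gq} reached time $n^{O(\log\log n)}$ for
groups whose soluble radical is central or elementary abelian.

Here we prove three results. First, permutational isomorphism and normalisers of
quasiprimitive groups can be computed in polynomial time
(Theorem~\ref{qp}). Second, isomorphism of groups with trivial Frattini subgroup
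can be decided in polynomial time (Theorem~\ref{ff}). These groups are exactly
the subdirect products of quasiprimitive groups. They include the groups treated
in~\cite{bcq}, and they include $G/\Phi(G)$ for every finite group $G$. Third,
isomorphism of groups with abelian Fitting subgroup can be decided in time
$n^{\log\log n+O(1)}$ (Theorem~\ref{main}). This class contains every group with
abelian soluble radical and every group with abelian Sylow subgroups. Our
methods do not test isomorphism of non-abelian nilpotent groups, and so the
general problem remains open.

The main step is to decide conjugacy of irreducible subgroups of $\GL(V)$ in
time polynomial in $|V|$. We attach to such a group a canonical decomposition of
$V$, and show that there are only polynomially many possibilities for a
conjugating element modulo the product of the layers of the components. This
product can be far too large to search. It need not lie in the group, because
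the decomposition need not be a blow-up, a phenomenon met in~\cite[Theorem~5.1]{bps}.
We show that the missing factor is nevertheless essentially unique, and that it
can be computed.

Several ingredients are classical. The reduction of linear groups through their
characteristic subgroups is standard in proofs of order bounds, such as those
in~\cite{gmp}. Section~\ref{full} is an algorithmic counterpart of work of Gross
and Kov\'acs~\cite{gk} and of Aschbacher and Scott~\cite{as}. The translation of
a subdirect product into a code comes from~\cite{bcgq,bcq}, and the use of
cohomology to lift isomorphisms comes from~\cite{ch,gq}. Some of the results that
we quote depend on the classification of finite simple groups.

Section~\ref{prelim} collects the known algorithms and bounds that we need. In
Section~\ref{full} we study subgroups with full components, and in
Section~\ref{lin} we apply this to irreducible groups. Quasiprimitive groups are
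treated in Section~\ref{quasi}. The two isomorphism tests for abstract groups
are given in Sections~\ref{frat} and~\ref{fit}.

All groups are finite, maps act on the right, and logarithms are to base $2$.
We write $F(G)$ for the Fitting subgroup, $\Phi(G)$ for the Frattini subgroup,
and $E(G)$ for the layer of $G$, which is the product of its subnormal
quasisimple subgroups. Conjugation by $t$ is denoted $\inn(t)$. If $G$ acts on a
set containing $W$, then $G_W$ is the setwise stabiliser of $W$, and $G^W$ is
the group that $G_W$ induces on $W$. All algorithms are deterministic and all
implied constants are absolute.

\section{Permutation groups and standard algorithms}\label{prelim}

Permutation groups are given by generators, and polynomial time refers to the
degree and the number of generators. A subgroup of $\GL(V)$, with $V$ a vector
space over a prime field $\F_p$, is regarded as a permutation group on $V$. The
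following tasks take polynomial time, both in permutation groups and in their
quotients; see~\cite{kl,luks,ser}.
\begin{itemize}
\item Finding orders, orbits, point stabilisers and normal closures, and testing
membership.
\item Deciding whether a map on generators extends to a homomorphism, and
finding kernels, images and preimages.
\item Finding $G\cap N$ and $C_G(N)$ when $G$ normalises $N$.
\item Finding the centre, the Fitting subgroup, and the non-abelian minimal
normal subgroups with their simple factors.
\item Finding generators and coset representatives for a subgroup of
polynomially bounded index in which membership can be tested.
\end{itemize}
In particular we can find $E(G)$ and its quasisimple factors, since
$E(G)Z(F)/Z(F)$ is the socle of $C_G(F)/Z(F)$, where $F=F(G)$.

For $G\leq\Sym\Omega$ and $G'\leq\Sym\Omega'$, let $\Iso(G,G')$ be the set of
bijections $x:\Omega\to\Omega'$ such that $G^x=G'$. For linear groups,
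$\Lin(G,G')$ is the set of linear maps in $\Iso(G,G')$. Both sets are unions of
cosets $xG'$, and both may be empty.

\begin{lemma}\label{induce}
Let $\varphi:M\to M'$ be an isomorphism between transitive groups of degree $n$.
There are at most $n$ bijections $x$ with $g^x=g\varphi$ for all $g\in M$, and
they can be listed in polynomial time. The same holds for linear bijections $x$,
if $M$ and $M'$ are irreducible groups on spaces with $n$ elements.
\end{lemma}
\begin{proof}
The map $x$ is determined by the image of one point, or of one non-zero vector,
respectively. We try every image.
\end{proof}

In particular, we can decide whether an automorphism of a transitive non-abelian
simple group is inner, and if so find the element that induces it. If $L$ is a
quasisimple permutation group, then $L/Z(L)$ acts faithfully and transitively on
the set of $Z(L)$-orbits inside any non-trivial $L$-orbit. So the same test is
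available for $L/Z(L)$.

\begin{lemma}\label{top}
Let $P$ and $P'$ be transitive groups of degree $k$. Then $\Iso(P,P')$ consists
of at most $2^{O(k)}$ cosets of $P'$, and representatives for them can be listed
in time $2^{O(k)}$.
\end{lemma}
\begin{proof}
Wiebking's algorithm~\cite{wie} finds the normaliser $N$ of $P'$ in the
symmetric group, and an element of $\Iso(P,P')$ if there is one, in time
$2^{O(k)}$. By Guralnick, Mar\'oti and Pyber~\cite{gmp},
$|N:P'|\leq168^{(k-1)/7}$.
\end{proof}

The next lemma is also known.

\begin{lemma}\label{simple}
Let $T$ and $T'$ be non-abelian simple permutation groups of degree at most $m$.
Then $|\Out T|\leq m$, and representatives for the isomorphisms $T\to T'$ modulo
$\Inn T'$ can be listed in polynomial time.
\end{lemma}

The inequality is in~\cite[Lemma~2.7]{ag}. For the algorithm, groups of order at
most $m^8$ are handled by trying all images of a generating pair. A larger group
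is alternating or classical. Kantor's algorithm~\cite{kan} constructs its natural
action, and there the isomorphisms are explicit; see also~\cite{kl,lm}.

\section{Subgroups with full components}\label{full}

Let $S=T_1\times\cdots\times T_r$ be a normal subgroup of a group $X$, where the
$T_i$ are non-abelian simple. We say that $G\leq X$ has {\em full components} on
$S$ if, for each $i$, the group of automorphisms of $T_i$ induced by $N_G(T_i)$
contains $\Inn T_i$. This is weaker than the condition $S\leq G$, which
corresponds to a blow-up.

A {\em strip} with support $J\subseteq\{1,\ldots,r\}$ is a subgroup of
$\prod_{j\in J}T_j$ that projects isomorphically onto each $T_j$ with $j\in J$.
A strip is self-normalising in $\prod_{j\in J}T_j$. By Scott's Lemma
(see~\cite{ps}), a subdirect subgroup of a product of non-abelian simple groups
is a direct product of strips with disjoint supports.

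\begin{lemma}\label{rigid}
Suppose that $G$ has full components on $S$, and set $D=G\cap S$. Let $S_0$ be
the product of those $T_i$ onto which $D$ projects trivially. Then $D$ is a direct
product of strips with disjoint supports, $N_S(D)=D\times S_0$, and $N_S(G)=D$.
\end{lemma}
\begin{proof}
The projection of $D$ on $T_i$ is invariant under $N_G(T_i)$, so it is $1$ or
$T_i$. The first two assertions follow. Now $N_S(G)$ contains $D$ and normalises
it, so it remains to consider $s\in S_0$ normalising $G$. As $G$ normalises
$S_0$, we have $[s,G]\leq G\cap S_0=1$. Hence the $i$-th coordinate of $s$ is
fixed by $N_G(T_i)$, and therefore by $\Inn T_i$. Thus $s=1$.
\end{proof}

\begin{proposition}\label{layer}
Let $E\leq\Sym\Omega$ be a central product of quasisimple groups, and let
$Z=Z(E)$. Suppose that $G,G'\leq\Sym\Omega$ normalise $E$, and that $GZ/Z$ and
$G'Z/Z$ have full components on $E/Z$. Then, in time polynomial in the input and
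in $|Z|$, we can list a set $\Lambda$ of at most $|Z|$ elements such that
$$
\{e\in E\mid G^e=G'\}=\Lambda\,(G'\cap E).
$$
\end{proposition}
\begin{proof}
Work in $\langle G,G',E\rangle/Z$. Write $S=T_1\times\cdots\times T_r$, $H$ and
$H'$ for the images of $E$, $G$ and $G'$, and put $D=H\cap S$ and $D'=H'\cap S$.
We first find $s\in S$ with $H^s=H'$, if one exists. If a step below fails, then
there is no such $s$.

We must have $D^s=D'$, so the strips of $D$ and $D'$ have the same supports. In
each support $J$ fix an index $i$. The two strips with support $J$ are described
by isomorphisms $\varphi_j,\varphi'_j:T_i\to T_j$ for $j\in J$, with $\varphi_i$
and $\varphi'_i$ the identity. These are read off from the projections onto
$T_i\times T_j$. Multiplying $s$ by an element of $D'$, we may assume that
$s_i=1$ for each chosen $i$. Then $\varphi'_j=\varphi_j\inn(s_j)$, and so $s_j$
is found by Lemma~\ref{induce}. After conjugating $H$ by the product of these
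$s_j$, we may assume that $D=D'$. By Lemma~\ref{rigid}, if a solution $s$ exists,
then there is one in $S_0$.

Let $s\in S_0$ be a solution. For $h\in H$ we have $h^s\in hS_0\cap H'$. Since
$H'\cap S_0=1$, this intersection has only one element. So we can compute $h^s$
from $h$ without knowing $s$. Fix $T_i\leq S_0$. The elements of $N_H(T_i)$ that
induce inner automorphisms on $T_i$ form a subgroup of index at most
$|\Out T_i|$, and we can find generators $h_1,h_2,\ldots$ for it. Let $h_l$
induce $\inn(t_l)$. The $t_l$ generate $T_i$, because $H$ has full components.
Moreover $h_l^s$ induces $\inn(t_l^{s_i})$. Hence we know the automorphism
$\inn(s_i)$ on generators of $T_i$, and we find $s_i$. Doing this for each $i$
gives one candidate for $s$, which we test.

Returning to the original $H$, suppose that $H^s=H'$, and let $e_0\in E$ be a
preimage of $s$. By Lemma~\ref{rigid}, the set of all solutions in $S$ is $sD'$.
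The preimage of $D'$ in $E$ is $G'Z\cap E=Z(G'\cap E)$. So every $e\in E$ with
$G^e=G'$ lies in $e_0Z(G'\cap E)$, and we take for $\Lambda$ the set of elements
of $e_0Z$ that conjugate $G$ to $G'$.
\end{proof}

\section{Canonical decompositions preserved by irreducible groups}\label{lin}

Let $H$ be a group and $F=F(H)$. Define abelian characteristic subgroups of $H$
by
$$
A_0=Z(F),\qquad A_{i+1}=Z\bigl(Z_2(C_F(A_i))\bigr),
$$
where $Z_2$ denotes the second centre. Since $A_i$ is central in $C_F(A_i)$, this
sequence is increasing. Let $A=A(H)$ be its last term, and put
$B=B(H)=Z_2(C_F(A))$. Then $B$ has class at most $2$ and $Z(B)=A$. Both subgroups
can be found in polynomial time. Note also that $Z(E(H))\leq Z(F)\leq A$.

\begin{lemma}\label{selfc}
With $E=E(H)$, we have $C_H(BE)=A$.
\end{lemma}
\begin{proof}
Let $F_0=C_F(A)$. Then $A\leq Z(F_0)\leq Z(B)=A$, and so $B/A=Z(F_0/A)$. The
group $C_F(B)$ is a normal subgroup of $F_0$ which meets $B$ in $A$. Since $F_0/A$
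is nilpotent, it follows that $C_F(B)=A$. Now let $C=C_H(BE)$, a normal subgroup
of $H$. We have $F(C)=C\cap F=A$. Also $E(C)=1$, since $E(C)$ lies in $E$ and
centralises $E$. So the generalised Fitting subgroup of $C$ is the central
subgroup $A$, whence $C=A$.
\end{proof}

We call an irreducible group $H\leq\GL(W)$ {\em reduced} if $W$ is homogeneous
both as an $A(H)$-module and as an $E(H)$-module.

For irreducible $G\leq\GL(V)$ we define a set $\D(G)$ of subspaces recursively.
If $G$ is reduced, then $\D(G)=\{V\}$. Otherwise take the first of $A(G)$ and
$E(G)$ for which $V$ is not homogeneous, and let $U_1,\ldots,U_m$ be its
homogeneous components. By Clifford's Theorem, $G$ permutes the $U_j$
transitively and each $G^{U_j}$ is irreducible. We let $\D(G)$ be the union of
the sets $\D(G^{U_j})$.

\begin{lemma}\label{canon}
The set $\D(G)=\{W_1,\ldots,W_k\}$ can be found in polynomial time. We have
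$V=W_1\oplus\cdots\oplus W_k$, the group $G$ is transitive on $\D(G)$, and each
component $G^{W_i}$ is irreducible and reduced. Every element of $\Lin(G,G')$
maps $\D(G)$ to $\D(G')$.
\end{lemma}
\begin{proof}
To find homogeneous components, list the submodules generated by single vectors
and compare the irreducible ones by trying all images of a generator. The other
assertions follow by induction on the dimension, since an element of $\Lin(G,G')$
conjugates $A(G)$ to $A(G')$ and $E(G)$ to $E(G')$. For transitivity, apply this
to the restrictions of the elements of $G$ to the $U_j$.
\end{proof}

The direct sum in Lemma~\ref{canon} gives a Cartesian decomposition of $V$ that
is invariant under the affine group $V\rtimes G$. We first deal with its
components.

\begin{proposition}\label{reduced}
Let $H\leq\GL(W)$ and $H'\leq\GL(W')$ be reduced, with $|W|=|W'|$. In polynomial
time we can list a set $\Lambda$ of size $|W|^{O(1)}$ such that
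$\Lin(H,H')=\Lambda\,E(H')$.
\end{proposition}
\begin{proof}
Let $A$, $B$, $E$ and $A'$, $B'$, $E'$ be the subgroups attached to $H$ and $H'$,
and let $d=\dim W$. We use repeatedly that $(\log d)^2\leq2d\leq2\log|W|$. As $A$
is abelian and $W$ is homogeneous, $A$ spans a finite field in $\End W$. Thus $A$
is cyclic, $|A|<|W|$, and $H$ induces a cyclic group of field automorphisms on
$A$.

{\em Step 1: isomorphisms $B\to B'$.} Since $H$ is irreducible, $p$ does not
divide $|B|$. Each absolutely irreducible constituent of $W$ for $B$ is faithful
on $A=Z(B)$. As $B$ has class at most $2$, the degree $b$ of such a constituent
satisfies $b^2=|B:A|$, and $b\leq d$. So $B$ is generated by a generator of $A$
and at most $2\log d$ further elements. Suppose that $|B|=|B'|$ and $|A|=|A'|$,
as we may. There are at most $|A|$ isomorphisms $A\to A'$. Given one of them,
the image of each further generator lies in one of $b^2$ cosets of $A'$, and its
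$b^2$-th power is prescribed. As $A'$ is cyclic and central in $B'$, each coset
contains at most $b^2$ elements with this power. Hence there are at most
$|A|\,d^{8\log d}=|W|^{O(1)}$ candidates, and we can list all isomorphisms
$B\to B'$.

{\em Step 2: isomorphisms $E\to E'$.} Suppose that $E\neq1$. Let
$L_1,\ldots,L_t$ be its quasisimple factors and $T_j=L_j/Z(L_j)$. An irreducible
$E$-submodule of $W$ is faithful, and it is absolutely irreducible over its
endomorphism field $\F_q$. So it is a tensor product of absolutely irreducible
$\F_qL_j$-modules, of dimensions $d_j\geq2$. Therefore $2^t\leq d$ and
$q^{d_1\cdots d_t}\leq|W|$. The group $T_j$ acts faithfully on the
one-dimensional subspaces of the $j$-th factor, so Lemma~\ref{simple} gives
$$
t!\prod_j|\Out T_j|\leq2^{t^2}q^{d_1+\cdots+d_t}\leq|W|^3.
$$
Thus we can list the isomorphisms $E/Z(E)\to E'/Z(E')$ modulo inner
automorphisms. Each has at most one lift $E\to E'$, because $E$ is perfect. To
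find it, form the subgroup of $E\times E'$ consisting of the pairs that correspond
modulo the centres. If the lift exists, then its graph is the derived subgroup of
this group. So we can list the isomorphisms $E\to E'$ modulo $\Inn E'$, and there
are at most $|W|^3$ of them.

By Lemma~\ref{selfc}, the kernel of $H\to\Aut B\times\Out E$ is $AE$. Hence these
two steps also show that $|H:E|$, and likewise $|H':E'|$, is at most
$|W|^{O(1)}$. Further, they give a list of $|W|^{O(1)}$ isomorphisms
$\beta:BE\to B'E'$ with the following property. If $x\in\Lin(H,H')$, then for
some $e\in E'$ the map $xe$ induces a member of the list.

{\em Step 3: extending $\beta$ to $H$.} Let $h_1,\ldots,h_m$ generate $H$. Put
$H_0=BE$ and $H_l=\langle H_{l-1},h_l\rangle$. For $l=1,\ldots,m$ we list all
homomorphisms $\alpha:H_l\to H'$ that extend $\beta$.

For $h\in H_l$, the automorphism that $h\alpha$ induces on $B'E'$ is determined by
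$h$ and $\beta$. By Lemma~\ref{selfc}, $h\alpha$ therefore lies in a prescribed
coset of $A'$. We can find this coset, or see that it does not exist. Indeed, we
run through coset representatives of $E'$ in $H'$, and test whether the remaining
automorphism is trivial on $B'$ and inner on $E'$. So each extension to $H_{l-1}$
gives at most $|A'|$ candidates for an extension to $H_l$.

It remains to bound the length of each list. Two extensions to $H_l$ differ by a
$1$-cocycle $Q\to A'$, where $Q=H_l/H_0$. Let $Q_0$ be the kernel of the action of
$Q$ on $A'$, so that $Q/Q_0$ is cyclic. A cocycle is determined by its restriction
to $Q_0$ and its value on one further element. The restriction is a homomorphism
into a cyclic group, and there are at most $|Q_0|$ of these. So each list has at
most $|Q|\,|A'|=|W|^{O(1)}$ members.

Finally, for each isomorphism $\alpha:H\to H'$ obtained in this way, we list the
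linear maps that induce it, using Lemma~\ref{induce}. These form the set
$\Lambda$.
\end{proof}

\begin{theorem}\label{irr}
Let $G\leq\GL(V)$ and $G'\leq\GL(V')$ be irreducible, with $|V|=|V'|$. In
polynomial time we can list a set $\Lambda$ of size $|V|^{O(1)}$ such that
$\Lin(G,G')=\Lambda G'$.
\end{theorem}
\begin{proof}
Let $\D(G)=\{W_1,\ldots,W_k\}$. By Lemma~\ref{canon} we may assume that
$\D(G')=\{W'_1,\ldots,W'_k\}$, as otherwise $\Lin(G,G')$ is empty. Note that
$k\leq\log|V|$. Let $H_i$ and $H'_i$ be the components, and let $P$ and $P'$ be
the transitive groups induced on the two decompositions. Set
$$
E=E(H_1)\times\cdots\times E(H_k)\leq\GL(V),
$$
and define $E'$ similarly. Then $G$ normalises $E$. Each element of $E(H_i)$ is
induced on $W_i$ by an element of $G$. So $G$, taken modulo $Z(E)$, has full
components on $E/Z(E)$. The same holds for $G'$ and $E'$. Moreover
$|Z(E')|\leq\prod_i|A(H'_i)|\leq|V|$.

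Let $x\in\Lin(G,G')$. It induces some $\sigma\in\Iso(P,P')$. After multiplying $x$
by an element of $G'$, we may assume that $\sigma$ is one of the $2^{O(k)}$
representatives given by Lemma~\ref{top}. The restriction of $x$ to $W_i$ lies in
$\Lin(H_i,H'_{i\sigma})$. So it has the form $y_ie_i$, where
$e_i\in E(H'_{i\sigma})$ and $y_i$ is in the list of Proposition~\ref{reduced}.
Thus $x=ye$, where $e\in E'$ and $y=y_1\oplus\cdots\oplus y_k$ runs through a
list of length at most
$$
2^{O(k)}\prod_i|W_i|^{O(1)}=|V|^{O(1)}.
$$
Each $y$ in this list satisfies $E^y=E'$. Hence $G^y$ normalises $E'$ and has full
components on $E'/Z(E')$. Proposition~\ref{layer}, applied to $G^y$ and $G'$,
lists the elements $e\in E'$ with $G^{ye}=G'$, modulo $G'\cap E'$. We let
$\Lambda$ consist of the resulting products $ye$.
\end{proof}

The following example shows that Proposition~\ref{layer} cannot be replaced by a
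search through the cosets of $G\cap E$ in $E$.

\begin{example}
Let $p$ and $k$ be odd primes, and let $W=\F_p^m$ with $m\geq3$. Let $G$ be the
group induced on $V=W\otimes\F_p^k$ by $\SL(W)$ and the monomial group
$\{\pm1\}\wr C_k$. Then $\D(G)$ consists of the $k$ obvious copies of $W$, and
$E=\SL(W)^k$. The image of $G\cap E$ in $E/Z(E)$ is a single strip. So
$|E:G\cap E|\geq|\mathrm{PSL}_m(p)|^{k-1}$. As $m$ grows, this exceeds every fixed
power of $|V|=p^{mk}$.
\end{example}

\section{Normalisers of quasiprimitive groups}\label{quasi}

\begin{theorem}\label{qp}
Let $G$ and $G'$ be quasiprimitive groups of degree $n$. In polynomial time we can
list a set $\Lambda$ of size $n^{O(1)}$ such that $\Iso(G,G')=\Lambda G'$. In
particular, we can decide in polynomial time whether $G$ and $G'$ are
permutationally isomorphic, and find the normaliser of $G$ in the symmetric group.
\end{theorem}
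\begin{proof}
Suppose first that $F(G)\neq1$. We may assume that $F(G')\neq1$ as well. Then
$V=F(G)$ is elementary abelian and regular, and a point stabiliser $G_\omega$ acts
faithfully and irreducibly on it. The same holds for $V'=F(G')$. Identify the two
point sets with $V$ and $V'$, taking $\omega$ and a point $\omega'$ as zero. An
element of $\Iso(G,G')$ that maps $\omega$ to $\omega'$ is linear, and hence
$\Iso(G,G')=\Lin(G_\omega,G'_{\omega'})V'$. Now Theorem~\ref{irr} applies.

Suppose next that $F(G)=1$. Let $M=T_1\times\cdots\times T_k$ be a minimal normal
subgroup of $G$, where each $T_i$ is isomorphic to a non-abelian simple group $T$.
Let $m$ be the least degree of a faithful permutation representation of $T$. We
claim that $n\geq m^{k/2}$. Since $G=MG_\omega$, the group $G_\omega$ is
transitive on the $T_i$. So either all projections of $M_\omega$ are proper or
all are surjective. In the first case $n\geq m^k$. In the second case $M_\omega$
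is a product of strips. Each support has size at least $2$, because $M_\omega$
contains no $T_i$, and so $n\geq|T|^{k/2}$. This proves the claim. It follows that
$k=O(\log n)$ and, by Lemma~\ref{simple}, that $|\Out T|^k\leq n^2$.

An element $x\in\Iso(G,G')$ conjugates $M$ to a non-abelian minimal normal
subgroup $M'=T'_1\times\cdots\times T'_k$ of $G'$. There are at most two choices
for $M'$. Let $P$ and $P'$ be the groups induced by $G$ and $G'$ on the simple
factors of $M$ and $M'$. Modulo $G'$, we may assume that $x$ induces one of the
representatives $\sigma$ of Lemma~\ref{top}. Modulo $M'$, we may then assume that
each induced isomorphism $T_i\to T'_{i\sigma}$ is in the list of
Lemma~\ref{simple}. This leaves $2^{O(k)}n^2=n^{O(1)}$ isomorphisms $M\to M'$. For
each of them we list the at most $n$ bijections that induce it, by
Lemma~\ref{induce}, and keep those that conjugate $G$ to $G'$.
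\end{proof}

\section{Subdirect products of quasiprimitive groups}\label{frat}

From now on groups are given by their multiplication tables, and $n$ denotes
their order.

The Frattini subgroup is the intersection of the cores of the maximal subgroups.
So a group with trivial Frattini subgroup is a subdirect product of primitive
groups. Conversely, the Frattini subgroup of a quasiprimitive group is trivial,
since it cannot supplement a point stabiliser. Hence the same is true of any
subdirect product of such groups.

For any group $G$ we can compute $\Phi(G)$ in polynomial time. Indeed, minimal
normal subgroups are normal closures of single elements. An abelian one, $N$,
lies in $\Phi(G)$ if and only if it has no complement, and this is decided by a
system of linear equations. If $N\leq\Phi(G)$, then we continue with $G/N$. If
there is no such $N$, then $\Phi(G)=1$.

Suppose that $\Phi(G)=1$. By Gasch\"utz~\cite{gas}, the group $A=F(G)$ is a direct
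product of abelian minimal normal subgroups, and it has a complement in $G$. Also
$Z(E(G))\leq\Phi(E(G))\leq\Phi(G)=1$, so $E(G)$ is the product of the non-abelian
minimal normal subgroups. Thus $K=G/A$ acts faithfully on $A\times E(G)$, and
$G\cong A\rtimes K$.

Choose minimal normal subgroups $U_1,\ldots,U_s$ as follows. Take all the
non-abelian ones, and one from each isomorphism class of $G$-modules among the
abelian ones. Let $\mu_j$ be the multiplicity of $U_j$ in $A$ if $U_j$ is abelian,
and let $\mu_j=1$ otherwise. Let $K_j\leq\Aut U_j$ be the group induced by $G$. We
call the triples $(U_j,K_j,\mu_j)$ the {\em constituents} of $G$, and identify $K$
with its image in $K_1\times\cdots\times K_s$. All this can be computed in
polynomial time. Since $\prod_j|U_j|\leq n$, we have $s\leq\log n$.

For a second such group $G'$ we use the same notation with primes. Let
$\Con(K_i,K'_j)$ be the set of group isomorphisms $x:U_i\to U'_j$ with
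$K_i^x=K'_j$.

\begin{lemma}\label{con}
The set $\Con(K_i,K'_j)$ has at most $|K_i|\,|U_i|^{O(1)}$ elements, and it can be
listed in time polynomial in $n$.
\end{lemma}
\begin{proof}
The group $K_i$ contains $\Inn U_i$, and $U_i$ is a minimal normal subgroup of
$G$. So no proper non-trivial subgroup of $U_i$ is $K_i$-invariant. Hence the
subgroup $U_i\rtimes K_i$ of the holomorph of $U_i$ is primitive on $U_i$. The
members of $\Con(K_i,K'_j)$ are exactly those elements of
$\Iso(U_i\rtimes K_i,U'_j\rtimes K'_j)$ that map $1$ to $1$ and conjugate $U_i$ to
$U'_j$. Both primitive groups have order at most $n^2$, so the result follows from
Theorem~\ref{qp}.
\end{proof}

An {\em equivalence} from $G$ to $G'$ consists of a bijection $\pi$ between their
constituents and maps $x_j\in\Con(K_j,K'_{j\pi})$, subject to two conditions. We
require that $\mu_j=\mu'_{j\pi}$ for all $j$, and that the induced isomorphism
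$\prod_jK_j\to\prod_jK'_j$ maps $K$ onto $K'$.

\begin{lemma}\label{equiv}
Suppose that $\Phi(G)=\Phi(G')=1$. If there is an equivalence from $G$ to $G'$,
then $G\cong G'$. Conversely, for every isomorphism $\theta:G\to G'$, the
isomorphism $K\to K'$ induced by $\theta$ is induced by an equivalence.
\end{lemma}
\begin{proof}
An equivalence gives an isomorphism $\alpha:K\to K'$. For each abelian $U_j$, the
map $x_j$ is an isomorphism of modules with respect to $\alpha$. As the
multiplicities agree, $A$ and $A'$ are isomorphic modules with respect to
$\alpha$. Therefore $A\rtimes K\cong A'\rtimes K'$.

Conversely, $U_j\theta$ is a minimal normal subgroup of $G'$. If it is
non-abelian, then it equals some $U'_{j\pi}$, and we let $x_j$ be the restriction
of $\theta$. If it is abelian, then we follow this restriction by a $G'$-module
isomorphism onto the chosen representative $U'_{j\pi}$. In both cases $x_j$
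carries the action of $g\in G$ to that of $g\theta$, as required.
\end{proof}

To find an equivalence we use the algorithm of Babai, Codenotti and
Qiao~\cite{bcq} for {\em twisted code equivalence}. Here we are given finite
alphabets $\Gamma_i$, groups $Y_i\leq\Sym\Gamma_i$, and two sets of words of
length $s$, in which each position carries a prescribed alphabet. A twisted
equivalence is a permutation of the positions that respects the alphabets,
followed in each position by an element of the corresponding $Y_i$. The algorithm
decides whether some twisted equivalence maps the first set of words onto the
second. Its running time is $2^{O(s)}$ times a polynomial in the sizes of the two
sets, of the $\Gamma_i$ and of the $Y_i$.

\begin{theorem}\label{ff}
Isomorphism of groups with trivial Frattini subgroup can be decided in polynomial
time. Consequently, for arbitrary groups $G$ and $G'$, we can decide in polynomial
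time whether $G/\Phi(G)\cong G'/\Phi(G')$.
\end{theorem}
\begin{proof}
Call two constituents of $G$ or $G'$ similar if they have the same multiplicity
and the corresponding set $\Con$ is non-empty. By Lemma~\ref{con} we can find the
similarity classes. If some class contains different numbers of constituents of
$G$ and of $G'$, then $G\not\cong G'$.

Otherwise choose a representative $(U,L,\mu)$ in each class. Take the set $L$ as
an alphabet, and let $Y$ be the group of permutations of $L$ induced by
$\Con(L,L)$. Identify every constituent with its representative by a fixed member
of the appropriate set $\Con$. Then $K$ and $K'$ become sets of at most $n$ words
of length $s\leq\log n$. They are twisted equivalent if and only if there is an
equivalence from $G$ to $G'$. By Lemma~\ref{con} the groups $Y$ have order
$n^{O(1)}$, so the algorithm of~\cite{bcq} runs in polynomial time. The result
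follows from Lemma~\ref{equiv}.
\end{proof}

\section{Groups with abelian Fitting subgroup}\label{fit}

We first show that, for arbitrary groups, there are few possibilities for an
isomorphism modulo the Fitting subgroup. We use a theorem of
Pyber~\cite[Theorem~2.10]{pyb}: in a primitive group of degree $m$, the product
of the orders of the abelian composition factors is at most $m^{13/4}$.

\begin{proposition}\label{cands}
Let $G$ and $G'$ be groups of order $n$, and let $s$ be the number of constituents
of $G/\Phi(G)$. In time $s!\,n^{O(1)}$ we can list a set of isomorphisms
$G/F(G)\to G'/F(G')$ that includes all those induced by isomorphisms $G\to G'$.
\end{proposition}
\begin{proof}
Since $F(G/\Phi(G))=F(G)/\Phi(G)$ by~\cite{gas}, we may assume that both Frattini
subgroups are trivial. By Lemma~\ref{equiv} it suffices to list, in polynomial
time, all equivalences with a given bijection $\pi$. Number the constituents of
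$G'$ so that $\pi$ is the identity.

Let $K_{[i]}$ be the projection of $K$ on the first $i$ coordinates. Let $X_i$ be
the set of tuples $(x_1,\ldots,x_i)$, with $x_j\in\Con(K_j,K'_j)$, that conjugate
$K_{[i]}$ to $K'_{[i]}$. Then $X_i\subseteq X_{i-1}\times\Con(K_i,K'_i)$. By
Lemma~\ref{con} we can list $X_1,\ldots,X_s$ in turn, provided that each has size
$n^{O(1)}$. If $X_i$ is non-empty, then it has the same size as the corresponding
set for the pair $(G,G)$. So, to bound $|X_i|$, we may assume that $G'=G$.

Now $X_i$ is a group. Let $Y_i\leq\Con(K_i,K_i)$ be the kernel of the projection
$X_i\to X_{i-1}$, and let $R_i\leq K_i$ be the kernel of $K_{[i]}\to K_{[i-1]}$.
Suppose that $y\in Y_i$ and $(k_1,\ldots,k_i)\in K_{[i]}$. Then
$(k_1,\ldots,k_{i-1},k_i^y)\in K_{[i]}$, and so $[k_i,y]\in R_i$. Therefore the
image of $Y_i\cap K_i$ in $K_i/R_i$ is central. Pyber's theorem, applied to the
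primitive group $U_i\rtimes K_i$, gives $|Z(K_i/R_i)|\leq|U_i|^{13/4}$. By
Lemma~\ref{con}, $|Y_i:Y_i\cap K_i|\leq|U_i|^{O(1)}$. Hence
$|Y_i|\leq|R_i|\,|U_i|^{O(1)}$, and
$$
|X_i|\leq\prod_{j\leq i}|Y_j|\leq|K_{[i]}|\prod_{j\leq i}|U_j|^{O(1)}\leq n^{O(1)}.
\qedhere
$$
\end{proof}

\begin{example}
The automorphisms of $G=\Sym(3)^s$ induce all $s!$ permutations of the coordinates
of $G/F(G)=C_2^s$. So the factor $s!$ in Proposition~\ref{cands} is necessary,
even though Theorem~\ref{ff} applies to $G$.
\end{example}

Two further results are needed in order to lift an isomorphism through an abelian
normal subgroup. Cioc\u anea-Teodorescu~\cite{ct} gave a polynomial-time algorithm
that decides whether two finite modules over a finite ring are isomorphic, and
finds an isomorphism if they are. By a lemma of Bass~\cite[Lemma~6.4]{bass}, if $J$
is a right ideal of a finite ring $R$ and $b\in R$, then $b+J$ contains a unit if
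and only if $bR+J=R$.

\begin{lemma}\label{lift}
Let $A$ and $A'$ be abelian normal subgroups of $G$ and $G'$, and let
$\alpha:G/A\to G'/A'$ be an isomorphism. We can decide in polynomial time whether
$\alpha$ is induced by an isomorphism $G\to G'$ that maps $A$ to $A'$.
\end{lemma}
\begin{proof}
Write $A$ and $A'$ additively, and regard $A'$ as a $G$-module by means of
$\alpha$. If $A$ and $A'$ are not isomorphic modules, then the answer is negative.
Otherwise we find a module isomorphism $\iota:A'\to A$ by~\cite{ct}.

For $g\in G$ choose $\tau(g)\in G'$ in the coset $(gA)\alpha$, and let
$z(g,h)=\tau(gh)^{-1}\tau(g)\tau(h)$, an element of $A'$. A map
$\theta:g\mapsto\tau(g)d(g)$, with $d(g)\in A'$, is a homomorphism if and only if
$$
d(gh)=z(g,h)+d(g)^h+d(h)\quad\mbox{for all }g,h\in G.
$$
This is a linear system over a finite abelian group, and we solve it in polynomial
time. If it has no solution, then the answer is negative. Otherwise the solutions
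form a coset of the group $Z^1(G,A')$ of $1$-cocycles.

The restrictions to $A$ of the corresponding maps $\theta$ are module
homomorphisms $A\to A'$. They form a coset $\beta+I$, where $I$ consists of the
restrictions of the cocycles. Moreover $\theta$ is an isomorphism if and only if
its restriction to $A$ is bijective. Let $R=\End_G(A')$. A cocycle followed by an
element of $R$ is again a cocycle, so $J=\iota I$ is a right ideal of $R$. Thus we
must decide whether $\iota\beta+J$ contains a unit. By the lemma of Bass, this
happens if and only if $1\in\iota\beta R+J$. Additive generators for $R$ and $J$
are found by solving linear systems, and so this condition can be tested in
polynomial time.
\end{proof}

\begin{theorem}\label{main}
Isomorphism of groups of order $n$ with abelian Fitting subgroup can be decided in
time $n^{\log\log n+O(1)}$.
\end{theorem}
\begin{proof}
Let $G$ and $G'$ be such groups. Apply Lemma~\ref{lift}, with $A=F(G)$ and
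$A'=F(G')$, to every isomorphism listed in Proposition~\ref{cands}. Then
$G\cong G'$ if and only if one of them lifts. Since $s\leq\log n$, the running
time is at most $s!\,n^{O(1)}\leq n^{\log\log n+O(1)}$.
\end{proof}

\end{document}
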